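\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\kk}{\mathsf{k}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Dsg}{\mathcal{D}_{\mathrm{sg}}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\CEnd}{\mathop{\mathcal{E}\mathit{nd}}\nolimits}
\newcommand{\CHom}{\mathop{\mathcal{H}\mathit{om}}\nolimits}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\rad}{rad}
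\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ob}{Ob}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[A local-to-global principle for noncommutative resolutions]
{A local-to-global principle\\for noncommutative crepant resolutions\\of threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a normal quasiprojective Gorenstein threefold over an algebraically
closed field of characteristic zero. We prove that $Y$ has a noncommutative
crepant resolution as soon as each of its local rings has one. The singularities
need not be isolated or compound Du Val. The proof combines a gluing theorem,
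valid in every dimension, with a partial crepant resolution of $Y$ for which the
obstruction to gluing is torsion.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

A \emph{noncommutative crepant resolution} (NCCR) of a normal Gorenstein domain
$R$ is an algebra $\End_R(M)$, with $M$ a nonzero reflexive module, which is
maximal Cohen--Macaulay over $R$ and has finite global dimension. Van den Bergh
introduced this notion in~\cite{V2}; see~\cite{V3} for a survey. On a normal
Gorenstein variety $Y$ one says that a reflexive sheaf $\CM$ gives an NCCR if all
its stalks do. The sheaf of algebras $\CEnd\CM$ then serves as a substitute for
a crepant resolution of $Y$.

Many constructions of NCCRs treat one singularity at a time. This is so for cones
over del Pezzo surfaces~\cite{V2} and for toric threefold
singularities~\cite{Br}. To use them on a variety with several singular points one
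needs an answer to the following question.

\medskip
\emph{If all local rings of\/ $Y$ have NCCRs, does $Y$ have one?}
\medskip

There are reasons for doubt. With completed local rings in place of local rings
the answer is negative already for nodal threefolds: by a theorem of Dao~\cite{D},
a factorial three-dimensional isolated hypersurface singularity has no NCCR.
Moreover, NCCRs are far from unique, and those chosen at different points usually
cannot be the stalks of one sheaf, even up to Morita equivalence
(see section~\ref{nodes}). Finally, in dimension four Hu and Schimpf~\cite{HS}
showed that gluing the same local derived categories in two ways can give
inequivalent categorical resolutions.

The closest earlier result is due to Van den Bergh. He constructed a global NCCR
from any projective crepant resolution with fibers of dimension at most
one~\cite{V1}. He also proved that a Gorenstein terminal affine threefold has an
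NCCR if and only if it has a projective crepant resolution~\cite{V2}. Together
with the theory of flops, this answers the question for terminal threefolds. For
canonical threefolds the fibers can be surfaces, and a crepant resolution no longer
guarantees an NCCR~\cite{D}. To our knowledge the question was open for such
threefolds, even when the singularities are isolated. We answer it.

\begin{theo}\label{theo1}
Let $Y$ be a normal quasiprojective Gorenstein threefold over an algebraically
closed field of characteristic zero. Assume that the local ring $\CO_{Y,y}$ has an
NCCR for every closed point $y$. Then there is a reflexive sheaf on $Y$ which
gives an NCCR and contains $\CO_Y$ as a direct summand.
\end{theo}

We do not try to glue the given local resolutions. We first construct a global
sheaf $\CM$ which gives an NCCR outside a finite set, and then add summands to it
at the remaining points. The second step works in any dimension. For a finite
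algebra $\Lambda$ over a noetherian local ring, let $G_0(\Lambda)$ be the
Grothendieck group of finitely generated $\Lambda$-modules, and put
\[
\Ob(\Lambda)=G_0(\Lambda)\big/\langle\text{projective modules, modules of finite length}\rangle .
\]

\begin{theo}\label{theo2}
Let $Y$ be a normal quasiprojective Gorenstein variety over an algebraically
closed field of characteristic zero. Let $\CM$ be a reflexive sheaf containing
$\CO_Y$ as a direct summand, such that $\CA=\CEnd\CM$ is maximal Cohen--Macaulay.
Assume that $\CM$ gives an NCCR outside a finite set $\Sigma$ of closed points, and
that for each $y\in\Sigma$ there is a reflexive $\widehat{\CO}_{Y,y}$-module $N_y$
such that
\begin{itemize}
\item $\widehat{\CM}_y\oplus N_y$ gives an NCCR of\/ $\widehat{\CO}_{Y,y}$;
\item the class of\/ $\Hom(\widehat{\CM}_y,N_y)$ in $\Ob(\widehat{\CA}_y)$ is torsion.
\end{itemize}
Then there is a reflexive sheaf $\CN$ such that $\CM\oplus\CN$ gives an NCCR of\/ $Y$.
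\end{theo}

The proof rests on Thomason's classification of dense subcategories~\cite{T}.
Its use in comparing singularity categories with those of completions is well
known, see~\cite{O,PS}. Here we apply it to the algebra $\CA$.

To deduce Theorem~\ref{theo1}, we obtain $\CM$ from Van den Bergh's tilting bundle
on a $\QQ$-factorial partial crepant resolution $Y'\to Y$ with fibers of dimension
at most one. The algebras attached to such partial resolutions were studied by
Iyama and Wemyss~\cite{IW2}, and their results in~\cite{IW1} provide the modules
$N_y$. The main point is that the groups $\Ob(\CA_y)$ are torsion. Classes of
divisors are controlled by the $\QQ$-factoriality of $Y'$, and classes of curves by
the local NCCRs. Both the existence of $N_y$ and the argument for curves are
special to dimension three, and we do not answer the question in higher dimensions.

Section~\ref{prelim} collects the results that we quote.
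In section~\ref{obs} we describe the objects whose class in $\Ob(\Lambda)$ vanishes.
Theorem~\ref{theo2} is proved in section~\ref{glue} and Theorem~\ref{theo1} in
section~\ref{three}. Section~\ref{ex} contains an application to commutative
resolutions and some examples.

\section{Preliminaries}\label{prelim}

\subsection{Notation}

Varieties are integral and quasiprojective over an algebraically closed field $\kk$
of characteristic zero. Points of varieties are closed unless we say otherwise.
Modules are finitely generated right modules, sheaves are coherent, and CM means
maximal Cohen--Macaulay over the commutative base. We write $\add M$ for the
category of direct summands of finite direct sums of copies of $M$.

For a noetherian ring $\Lambda$, we denote by $\D^b(\Lambda)$ the bounded derived
category of $\Lambda$-modules, and by $\Dsg(\Lambda)$ its quotient by the perfect
complexes. For a noetherian scheme $X$ we use $\D^b(X)$ and $G_0(X)$ for the bounded
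derived category and the Grothendieck group of coherent sheaves.

We will often use the following standard fact. It is proved by passing to the
completion and taking minimal projective resolutions.

\begin{lemma}\label{simple}
Let $\Lambda$ be a finite algebra over a commutative noetherian local ring.
An object $Q\in\D^b(\Lambda)$ is perfect if and only if\/ $\Ext^i(Q,S)=0$ for all
simple modules $S$ and $i\gg0$. The global dimension of $\Lambda$ is finite if and
only if all simple modules are perfect. Neither property is affected by completion.
\end{lemma}

\subsection{Modifying modules}

In this subsection $R$ is the local ring of a normal Gorenstein variety at a
point, or the completion of such a ring.

\begin{definition}[\cite{IW1,V2}]
A nonzero reflexive $R$-module $M$ is \emph{modifying} if $\End_R(M)$ is CM.
It \emph{gives an NCCR} if, in addition, $\End_R(M)$ has finite global dimension.
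A reflexive sheaf has one of these properties if all its stalks have it.
\end{definition}

Both properties depend only on $\add M$, and both can be checked after completion.

\begin{lemma}\label{gor}
Let $M$ be a modifying $R$-module and $\Lambda=\End_R(M)$.
\begin{enumerate}
\item The trace form gives an isomorphism of bimodules $\Lambda\cong\Hom_R(\Lambda,R)$.
\item A CM $\Lambda$-module of finite projective dimension is projective.
\item If two CM $\Lambda$-modules are isomorphic in $\Dsg(\Lambda)$, then they become
isomorphic after adding projective summands.
\end{enumerate}
\end{lemma}
\begin{proof}
The map in (1) is a map of reflexive $R$-modules. It is bijective in codimension
one, where $M$ is free, so it is bijective. Since $\Lambda$ is CM, we get
$\Ext^i_\Lambda(P,\Lambda)\cong\Ext^i_R(P,R)$ for every left or right
$\Lambda$-module $P$. Hence $\Lambda$ has finite injective dimension on both sides,
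and $P$ is CM if and only if $\Ext^{>0}_\Lambda(P,\Lambda)=0$.

A nonzero module of projective dimension $n<\infty$ has
$\Ext^n_\Lambda(P,\Lambda)\ne0$, which gives (2). Statement (3) follows from
Buchweitz's equivalence between $\Dsg(\Lambda)$ and the stable category of CM
modules \cite[Theorem~4.4.1]{Bu}.
\end{proof}

By (2), the global dimension of an NCCR of $R$ is at most $\dim R$. So for an affine
variety our definition agrees with the definition for its coordinate ring.

\begin{lemma}\label{open}
Let $\CM$ be a nonzero reflexive sheaf on a normal Gorenstein variety $Y$.
The set of points at which $\CM$ gives an NCCR is open.
\end{lemma}
\begin{proof}
We may assume that $Y$ is affine. Put $\Lambda=\End(\CM)$. The locus where $\Lambda$
is CM is open. The algebra $\Lambda^e=\Lambda^{\mathrm{op}}\otimes_\kk\Lambda$ is
finite over $Y\times Y$, and the locus in $Y\times Y$ where the $\Lambda^e$-module
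$\Lambda$ is perfect is open as well. The simple $\Lambda^e$-modules over a point
$(y,y)$ are the modules $\Hom_\kk(S,S')$, where $S,S'$ are simple
$\Lambda_y$-modules, and
\[
\Ext^i_{\Lambda^e}(\Lambda,\Hom_\kk(S,S'))\cong\Ext^i_\Lambda(S,S').
\]
By lemma~\ref{simple}, the bimodule $\Lambda$ is perfect at $(y,y)$ if and only if
$\Lambda_y$ has finite global dimension.
\end{proof}

\subsection{Morphisms with one-dimensional fibers}

For a morphism $Y'\to Y$ and a point $y\in Y$ we write
$Y'_y=Y'\times_Y\Spec\CO_{Y,y}$. The next proposition is essentially contained
in~\cite{V1}; see also~\cite{IW2}.

\begin{proposition}\label{vdb}
Let $f\colon Y'\to Y$ be a projective birational morphism of Gorenstein varieties
with canonical singularities. Assume that $K_{Y'}=f^*K_Y$ and that the fibers of $f$
have dimension at most one. Then there is a modifying sheaf $\CM$ on $Y$, containing
$\CO_Y$ as a direct summand, such that $\CA=\CEnd\CM$ has the following properties
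at every point $y\in Y$.
\begin{enumerate}
\item There is an $\CO_{Y,y}$-linear equivalence $\Phi\colon\D^b(Y'_y)\to\D^b(\CA_y)$.
It identifies complexes supported on $f^{-1}(y)$ with complexes whose cohomology
has finite length.
\item The functor $\Phi$ takes perfect complexes to perfect complexes.
\item If\/ $Y'$ is smooth along $f^{-1}(y)$, then $\CM_y$ gives an NCCR.
\end{enumerate}
\end{proposition}
\begin{proof}
Canonical singularities are rational, so $Rf_*\CO_{Y'}=\CO_Y$. By
\cite[Theorem~A and \S3.3]{V1}, the category of perverse coherent sheaves of $f$ has
a local projective generator $\CP$. Any such generator is a vector bundle with
$R^{>0}f_*\CEnd\CP=0$, and $Rf_*\CHom(\CP,-)$ is an equivalence onto the bounded
derived category of $\CA=f_*\CEnd\CP$, also after localization on $Y$. The sheaf
$\CO_{Y'}$ is a local projective, so we may add it to $\CP$ as a direct summand.

Since $f$ is crepant, $f^!\CO_Y\cong\CO_{Y'}$. Grothendieck duality gives
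\[
R\CHom(\CA,\CO_Y)\cong Rf_*\big((\CEnd\CP)^\vee\big)\cong\CA ,
\]
so $\CA$ is CM. Its direct summand $\CM=f_*\CP$ is then CM, hence reflexive, and
$\CO_Y$ is a direct summand of $\CM$. The map of reflexive sheaves $\CA\to\CEnd\CM$
is an isomorphism, because $f$ is an isomorphism outside a subset of codimension
at least two in $Y$.

The equivalence is linear, so it preserves the objects whose identity morphism is
killed by a power of the maximal ideal. This proves (1). Let $E$ be a perfect
complex on $Y'_y$ and $S$ a simple $\CA_y$-module. Then
$\Ext^i(\Phi E,S)=\Ext^i(E,\Phi^{-1}S)$ vanishes for $i\gg0$, and (2) follows from
lemma~\ref{simple}. In the situation of (3) every object of $\D^b(Y'_y)$ is perfect,
so all simple $\CA_y$-modules are perfect by (2).
\end{proof}

\subsection{Two theorems in dimension three}

\begin{theorem}[{Iyama--Wemyss \cite[Corollary~4.18 and Proposition~5.11]{IW1}}]\label{iw}
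Let $R$ be the local ring of a normal Gorenstein threefold at a point. If $R$ has an
NCCR, then for every modifying $R$-module $M$ there is a reflexive $R$-module $N$
such that $M\oplus N$ gives an NCCR.
\end{theorem}

\begin{theorem}[{Van den Bergh \cite[Theorem~6.3.1]{V2}}]\label{moduli}
Let $V=\Spec A$ be a normal Gorenstein affine threefold, and let $M=A\oplus M'$ give
an NCCR $\Lambda=\End_A(M)$. Then there are a projective crepant resolution $X\to V$
and an $A$-linear equivalence $\D^b(X)\cong\D^b(\Lambda)$.
\end{theorem}

\begin{remark}\label{modrem}
The variety $X$ is a component of a moduli scheme of stable $\Lambda$-modules, and
any generic stability parameter can be used. In particular, let $r$ be the rank of
$M'$, and take the fine moduli scheme over $V$ of $\Lambda$-modules with dimension
vector $(1,r)$ which are generated by their first component. Then $X$ is the closure
of the preimage of the locus where $M$ is locally free. The equivalence is induced
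by the universal module, and the determinant of this module is ample over $V$.
\end{remark}

\section{The obstruction group}\label{obs}

In this section $R$ is a commutative noetherian local ring of dimension $d\ge1$,
$U$ is its punctured spectrum, and $\Lambda$ is a finite $R$-algebra.

\begin{proposition}\label{finite}
Assume that $\Lambda_\fp$ has finite global dimension for every $\fp\in U$.
If the class of $P\in\D^b(\Lambda)$ in $\Ob(\Lambda)$ is zero, then $P$ is isomorphic
in $\Dsg(\Lambda)$ to a bounded complex of modules of finite length.
\end{proposition}

We call a morphism in $\D^b(\Lambda)$ a \emph{$U$-isomorphism} if its cone has
cohomology of finite length. Let $\CT\subset\D^b(\Lambda)$ be the full subcategory of
objects $P$ which admit a $U$-isomorphism $Q\to P$ with $Q$ perfect.

Choose a system of parameters $x_1,\dots,x_d$ of $R$. Let $K_n$ be the Koszul complex
of $x_1^n,\dots,x_d^n$, placed in degrees $[-d,0]$, and put $I_n=(K_n/R)[-1]$, so that
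there is a triangle $I_n\to R\to K_n$. The map $P\otimes_RI_n\to P$ is a
$U$-isomorphism for any $P$, and $P\otimes_RI_n$ is perfect when $P$ is. The direct
limit of the dual complexes $I_n^\vee$ is the \v{C}ech complex of the covering of $U$
by the open sets $x_i\ne0$. Hence for $P,P'\in\D^b(\Lambda)$ we have
\begin{equation}\label{cech}
\varinjlim_n\Hom(P\otimes_RI_n,P')\cong H^0\big(U,\RHom_\Lambda(P,P')|_U\big).
\end{equation}

\begin{lemma}\label{tri}
The subcategory $\CT$ is triangulated.
\end{lemma}
\begin{proof}
It is closed under shifts. Let $P_1\to P_2$ be a morphism in $\CT$. Choose
$U$-isomorphisms $Q_i\to P_i$ with $Q_i$ perfect, and let $F$ be the cone of
$Q_2\to P_2$. Since $F|_U=0$, formula~\eqref{cech} shows that the composition
$Q_1\to P_1\to P_2\to F$ vanishes on $Q_1\otimes_RI_n$ for some $n$. After replacing
$Q_1$ by $Q_1\otimes_RI_n$, we can therefore lift $Q_1\to P_2$ to a morphism
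$Q_1\to Q_2$. Its cone is perfect and maps to the cone of $P_1\to P_2$. This map is a
$U$-isomorphism by the five lemma.
\end{proof}

\begin{lemma}\label{dense}
If $\Lambda_\fp$ has finite global dimension for every $\fp\in U$, then every object
of\/ $\D^b(\Lambda)$ is a direct summand of an object of\/ $\CT$.
\end{lemma}
\begin{proof}
Let $P\in\D^b(\Lambda)$. It is perfect at every point of the quasicompact scheme $U$.
So there is an integer $c$ such that $\RHom_\Lambda(P,Z)|_U$ has no cohomology above
degree $c$ for any $\Lambda$-module $Z$. Truncating a projective resolution of $P$,
we get for $j\gg0$ a triangle
\[
Q\to P\to Z[j]
\]
with $Q$ perfect and $Z$ a module. The scheme $U$ is covered by $d$ affine open sets,
so the right hand side of~\eqref{cech} vanishes for $P'=Z[j]$ if $j\ge c+d$. Then for
some $n$ the map $P\otimes_RI_n\to P$ lifts to a morphism $s\colon P\otimes_RI_n\to Q$.
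Let $C$ be the cone of $s$. Over $U$ the morphism $s$ is a section of $Q\to P$.
Therefore $Q\to P\oplus C$ is a $U$-isomorphism, and $P\oplus C\in\CT$.
\end{proof}

\begin{proof}[Proof of proposition~\ref{finite}]
Thomason's theorem \cite[Theorem~2.1]{T} says that a strictly full dense triangulated
subcategory of an essentially small triangulated category contains every object whose
class in the Grothendieck group lies in the subgroup generated by the subcategory.
By lemmas~\ref{tri} and~\ref{dense} it applies to $\CT$. Since $\CT$ contains all
projective modules and all modules of finite length, we conclude that $P\in\CT$.

So $P$ is isomorphic in $\Dsg(\Lambda)$ to a bounded complex whose cohomology has
finite length. By the Artin--Rees lemma, such a complex is quasiisomorphic to a bounded
complex of modules of finite length.
\end{proof}

\section{Gluing}\label{glue}

Here we prove Theorem~\ref{theo2}, whose notation and assumptions we keep.
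The idea is that a complex of modules of finite length extends by zero to the whole of
$Y$. First we check that proposition~\ref{finite} applies to the completion.

\begin{lemma}\label{ascent}
Let $y\in\Sigma$, $R=\CO_{Y,y}$ and $\Lambda=\CA_y$. Then $\widehat{\Lambda}_\fq$ has
finite global dimension for every nonmaximal prime $\fq\subset\widehat{R}$.
\end{lemma}
\begin{proof}
The prime $\fp=\fq\cap R$ is not maximal, so its closure in $Y$ contains a point outside
$\Sigma$. Thus $\Lambda_\fp$ has finite global dimension. Put
\[
\Gamma=(\Lambda_\fp/\rad\Lambda_\fp)\otimes_{R_\fp}\widehat{R}_\fq .
\]
By flatness, $\Gamma$ has finite projective dimension over $\widehat{\Lambda}_\fq$.
The algebra $\Lambda_\fp/\rad\Lambda_\fp$ is separable over the residue field of $\fp$,
since the characteristic is zero. The ring $\widehat{R}_\fq/\fp\widehat{R}_\fq$ is
regular, since $R$ is excellent. Hence $\Gamma$ has finite global dimension.

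The ideal $\rad\Lambda_\fp$ is nilpotent modulo $\fp$, so every simple
$\widehat{\Lambda}_\fq$-module is a $\Gamma$-module. It therefore has finite projective
dimension over $\widehat{\Lambda}_\fq$, and we apply lemma~\ref{simple}.
\end{proof}

Next we replace a complex on $Y$ by a sheaf.

\begin{lemma}\label{approx}
Let $F$ be a bounded complex of coherent $\CA$-modules. There is a CM $\CA$-module $\CG$
such that $\CG_z\cong F_z$ in $\Dsg(\CA_z)$ for every point $z\in Y$.
\end{lemma}
\begin{proof}
Fix an ample line bundle $\CO_Y(1)$. Every coherent left or right $\CA$-module is a
quotient of a finite sum of modules $\CA(n)$, $n\in\ZZ$. Take a bounded above resolution
$\CQ^\bullet$ of $F$ by such sums, and let $\CZ$ be the cokernel of
$\CQ^{-j-1}\to\CQ^{-j}$. For $j\gg0$ the sheaf $\CZ$ is CM by the depth lemma, and
$F_z\cong\CZ_z[j]$ in $\Dsg(\CA_z)$ for all $z$.

It remains to realize the shift. Let $\CZ$ be any CM $\CA$-module. Its dual
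$\CZ^\vee=\CHom(\CZ,\CO_Y)$ is a CM left $\CA$-module. Choose a surjection
$\CQ\to\CZ^\vee$ from a finite sum of modules $\CA(n)$. Its kernel is CM, so dualizing
gives an exact sequence of CM right $\CA$-modules
\[
0\to\CZ\to\CQ^\vee\to\CZ'\to0 .
\]
The stalks of $\CQ^\vee$ are projective by lemma~\ref{gor}(1). Hence
$\CZ'_z\cong\CZ_z[1]$ in $\Dsg(\CA_z)$. Repeating this $j$ times we obtain $\CG$.
\end{proof}

\begin{proposition}\label{extend}
For each $y\in\Sigma$ there is a CM sheaf $\CN^{(y)}$ on $Y$ such that
\[
\add\big(\widehat{\CM}_y\oplus\widehat{\CN}^{(y)}_y\big)=\add\big(\widehat{\CM}_y\oplus N_y\big)
\qquad\text{and}\qquad
\CN^{(y)}_z\in\add\CM_z\quad\text{for all $z\ne y$}.
\]
\end{proposition}
\begin{proof}
Replacing $N_y$ by a direct sum of copies of it, we may assume that the class of
$P=\Hom(\widehat{\CM}_y,N_y)$ in $\Ob(\widehat{\CA}_y)$ is zero. The module $P$ is CM,
being a direct summand of $\End(\widehat{\CM}_y\oplus N_y)$.

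By lemma~\ref{ascent} and proposition~\ref{finite}, $P$ is isomorphic in
$\Dsg(\widehat{\CA}_y)$ to a bounded complex $F$ of modules of finite length. We regard
$F$ as a complex of coherent $\CA$-modules supported at $y$, and take the sheaf $\CG$
given by lemma~\ref{approx}. For $z\ne y$ we have $F_z=0$, so $\CG_z$ is projective by
lemma~\ref{gor}(2). At $y$, lemma~\ref{gor}(3) gives an isomorphism
\begin{equation}\label{stable}
\widehat{\CG}_y\oplus Q\cong P\oplus Q'
\end{equation}
with projective $\widehat{\CA}_y$-modules $Q$ and $Q'$.

Let $e\in\End(\CM)$ be the projector onto the summand $\CO_Y$, and put $\CN^{(y)}=\CG e$.
It is a direct summand of the $\CO_Y$-module $\CG$, so it is CM. We have $\CA e=\CM$ and
$Pe=N_y$. In particular, multiplication by $e$ takes projective $\CA_z$-modules to
$\add\CM_z$, which gives the second property. The first follows by
multiplying~\eqref{stable} by $e$.
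\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo2}]
Put $\CN=\bigoplus_{y\in\Sigma}\CN^{(y)}$. This sheaf is CM, hence reflexive. For
$z\notin\Sigma$ we have $\add(\CM_z\oplus\CN_z)=\add\CM_z$. For $y\in\Sigma$ we have
$\add(\widehat{\CM}_y\oplus\widehat{\CN}_y)=\add(\widehat{\CM}_y\oplus N_y)$. So
$\CM\oplus\CN$ gives an NCCR at every point.
\end{proof}

\section{Threefolds}\label{three}

From now until the end of this section $Y$ is a normal Gorenstein threefold whose local
rings have NCCRs.

\subsection{A partial resolution}

Let $y\in Y$. By theorem~\ref{iw}, the ring $\CO_{Y,y}$ has an NCCR given by a module of
the form $\CO_{Y,y}\oplus N$. We extend $N$ to a reflexive sheaf and apply
lemma~\ref{open} and theorem~\ref{moduli}. This gives an affine neighborhood $V$ of $y$,
an NCCR $\Lambda$ of $V$, and a projective crepant resolution with an $\CO(V)$-linear
equivalence
\begin{equation}\label{local}
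\pi\colon X\to V,\qquad \Psi\colon\D^b(X)\xrightarrow{\ \sim\ }\D^b(\Lambda).
\end{equation}
In particular, $Y$ has canonical singularities.

\begin{lemma}\label{partial}
There is a projective birational morphism $f\colon Y'\to Y$ such that
\begin{enumerate}
\item $Y'$ is $\QQ$-factorial, Gorenstein and canonical, and $K_{Y'}=f^*K_Y$;
\item the fibers of $f$ have dimension at most one;
\item the image $\Sigma\subset Y$ of the singular locus of\/ $Y'$ is finite.
\end{enumerate}
\end{lemma}
\begin{proof}
There are only finitely many exceptional divisors over $Y$ with discrepancy zero, since
each of them appears on any resolution. By \cite[Corollary~1.4.3]{BCHM}, any set of such
divisors is the set of exceptional divisors of a projective birational morphism
$f\colon Y'\to Y$ with $Y'$ normal and $\QQ$-factorial. We take the set of those whose
center on $Y$ is a curve. Then $K_{Y'}=f^*K_Y$, and (1) follows. A two-dimensional
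component of a fiber would be an exceptional divisor whose center is a point, so (2) holds.

Suppose that (3) fails. Then $Y'$ is singular along a curve whose image in $Y$ is a curve.
At the generic point of this curve $Y'$ has a Du Val singularity. So this curve is the
center of a divisor of discrepancy zero over $Y'$, and hence over $Y$. This divisor belongs
to the chosen set but does not appear on $Y'$, which is a contradiction.
\end{proof}

We fix such a morphism $f$. Let $\CM$ and $\CA=\CEnd\CM$ be the sheaves given by
proposition~\ref{vdb}. Then $\CM$ gives an NCCR outside $\Sigma$.

\subsection{Classes of curves}

Fix a point $y\in Y$. Let $U$ be the punctured spectrum of $\CO_{Y,y}$, and let
$U'=Y'\times_YU$. By lemma~\ref{partial} the scheme $U'$ is regular. Both $U'$ and
$X\times_VU$ are crepant resolutions of the normal excellent two-dimensional scheme $U$.
So both are its minimal resolution, and
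\[
U'\cong X\times_VU .
\]

\begin{lemma}\label{points}
For every closed point $u\in U'$, the class of the skyscraper sheaf $\CO_u$ in $G_0(U')$ is
torsion.
\end{lemma}
\begin{proof}
The closure of $u$ in $X$ is a curve $C$. Let $E=\pi^{-1}(y)$, and let $S_1,\dots,S_r$ be
the two-dimensional components of $E$. Suppose that a divisor $\sum a_iS_i$ has degree zero
on all curves in $E$. Then it is exceptional and numerically trivial over $V$, so it is zero
by the negativity lemma \cite[Lemma~3.39]{KM}. Hence the vectors $(Z\cdot S_i)_{i}$, for
curves $Z\subset E$, span $\QQ^r$. We can therefore find integers $a>0$ and $b_j$, and curves
$Z_j\subset E$, such that
\[
\Big(aC-\sum b_jZ_j\Big)\cdot S_i=0\qquad\text{for $i=1,\dots,r$}.
\]
Put $\alpha=a[\CO_C]-\sum b_j[\CO_{Z_j}]\in G_0(X)=K_0(X)$. We have
$\ch_0(\alpha)=\ch_1(\alpha)=0$ and $\ch_2(\alpha)=aC-\sum b_jZ_j$.

Let $W\subset E$ be an integral closed subscheme. It is projective, so we can compute
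$\chi(\alpha,\CO_W)=\chi(W,\alpha^\vee|_W)$ by the Riemann--Roch theorem
\cite[Corollary~18.3.1]{F}. The result is zero if $\dim W\le1$. If $W=S_i$, it is
$\ch_2(\alpha)\cdot S_i$, which is also zero. Hence $\chi(\alpha,F)=0$ for every
$F\in\D^b(X)$ supported on $E$.

Now we use the equivalence $\Psi$ of~\eqref{local}. Being linear, it preserves supports in
$V$. So $\chi(\Psi\alpha,S)=0$ for every simple $\Lambda_y$-module $S$. Since $\Lambda_y$ has
finite global dimension, the image of $\Psi\alpha$ in $G_0(\Lambda_y)$ has the form $[P]-[P']$
with projective modules $P$ and $P'$. We have just shown that
$\dim\Hom(P,S)=\dim\Hom(P',S)$ for all simple $S$. The ring $\Lambda_y$ is semilocal, so
$P/\rad P\cong P'/\rad P'$, and therefore $P\cong P'$.

Thus $\Psi\alpha$ vanishes in $G_0(\Lambda_y)$. By the localization sequence, it is a
combination of classes of $\Lambda$-modules whose support in $V$ does not contain $y$.
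Applying $\Psi^{-1}$, we see that $\alpha$ restricts to zero on $X\times_V\Spec\CO_{Y,y}$, and
hence on $U'$. But the restriction of $\alpha$ to $U'$ is $a[\CO_u]$.
\end{proof}

\subsection{The obstruction is torsion}

\begin{proposition}\label{torsion}
The group $\Ob(\CA_y)$ is torsion for every point $y\in Y$.
\end{proposition}
\begin{proof}
The equivalence $\Phi$ of proposition~\ref{vdb} induces a surjection
$G_0(Y'_y)\to\Ob(\CA_y)$. By part (1) of that proposition it kills the classes supported on
$f^{-1}(y)$, so it factors through $G_0(U')$. By part (2) it kills the classes of line bundles.
Let $H\subset G_0(U')$ be the subgroup generated by the restrictions of line bundles on $Y'$.
It suffices to show that $G_0(U')/H$ is torsion.

The group $G_0(U')$ is generated by the structure sheaves of $U'$, of its prime divisors, and of
its closed points. The first class lies in $H$, and the classes of points are torsion by
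lemma~\ref{points}. Let $D\subset Y'$ be the closure of a prime divisor of $U'$. Since $Y'$ is
$\QQ$-factorial, $mD$ is Cartier for some $m>0$. The class
\[
[\CO_{mD}]=[\CO_{Y'}]-[\CO_{Y'}(-mD)]
\]
restricts to an element of $H$. This element differs from $m[\CO_{D\cap U'}]$ by a sum of classes
of closed points. So $[\CO_{D\cap U'}]$ is torsion modulo $H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo1}]
The sheaf $\CM$ is modifying, contains $\CO_Y$ as a direct summand, and gives an NCCR outside the
finite set $\Sigma$. Let $y\in\Sigma$. By theorem~\ref{iw} there is a reflexive
$\CO_{Y,y}$-module $N$ such that $\CM_y\oplus N$ gives an NCCR. The class of $\Hom(\CM_y,N)$ in
$\Ob(\CA_y)$ is torsion by proposition~\ref{torsion}. Completion induces a homomorphism
$\Ob(\CA_y)\to\Ob(\widehat{\CA}_y)$, so $N_y=\widehat{N}$ satisfies both conditions of
Theorem~\ref{theo2}. That theorem gives the required sheaf.
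\end{proof}

\section{An application and examples}\label{ex}

\subsection{Commutative resolutions}

Theorem~\ref{theo1} reduces the existence of an NCCR to the existence of a commutative crepant
resolution and a condition on finitely many local rings.

\begin{corollary}\label{cor}
For a normal Gorenstein threefold $Y$ the following conditions are equivalent.
\begin{enumerate}
\item $Y$ has an NCCR.
\item $Y$ has a projective crepant resolution $X\to Y$, and $\CO_{Y,y}$ has an NCCR for each of
the finitely many points $y$ whose fiber has dimension two.
\end{enumerate}
If they hold, then a projective crepant resolution $X$ and an NCCR $\CA$ can be chosen so that
$\D^b(X)$ is equivalent to the bounded derived category of coherent $\CA$-modules.
\end{corollary}
\begin{proof}
Assume (2). Over the complement of the finite set in question the fibers have dimension at most
one, so the local rings there have NCCRs by proposition~\ref{vdb}. Now Theorem~\ref{theo1}
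gives (1).

Assume (1). By Theorem~\ref{theo1} there is an NCCR $\CA$ given by a sheaf of the form
$\CO_Y\oplus\CM'$. The moduli problem of remark~\ref{modrem} commutes with restriction to open
subsets. If we normalize the universal module by trivializing its first component, then the
resolutions of the affine open subsets of $Y$ glue together with their universal modules. We obtain
a projective crepant resolution $X\to Y$ and a pair of adjoint functors between the two derived
categories. Their unit and counit are isomorphisms, since by theorem~\ref{moduli} this holds
locally on $Y$.
\end{proof}

\subsection{Nodes}\label{nodes}

The local resolutions in Theorem~\ref{theo1} cannot be prescribed. Let $Y$ be the hypersurface
$uv=x(x+t^2-1)$ in $\mathbb{A}^4$. It has two nodes $y_\pm$, at $u=v=x=0$, $t=\pm1$. The divisor
$D=\{u=x=0\}$ generates the class group of $Y$ and has infinite order in both local class groups.
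Each of the modules $\CO\oplus\CO(D)$ and $\CO\oplus\CO(-D)$ gives an NCCR at both nodes. However,
no reflexive sheaf has stalks with the same indecomposable summands as the first module at $y_+$
and as the second at $y_-$. Its determinant would be both a positive and a negative multiple of $D$.

The torsion condition in Theorem~\ref{theo2} cannot be dropped either. On a factorial threefold
with a node take $\CM=\CO_Y$. The completion at the node has an NCCR with a free summand, but $Y$
has no NCCR by~\cite{D}.

\subsection{Toric singularities}

Let $Y$ be a normal Gorenstein threefold covered by open subsets which admit \'etale morphisms to
Gorenstein affine toric threefolds. The latter have NCCRs by Broomhead's theorem~\cite{Br}. NCCRs
pull back along \'etale morphisms, because they can be recognized after completion. So $Y$ has an
NCCR by Theorem~\ref{theo1}.

\subsection{Cones over products of lines}

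Theorem~\ref{theo2} also gives NCCRs in higher dimensions from purely formal data. Let $R$ be the
anticanonical ring of $Z=(\PP^1)^n$, where $n\ge2$, and put
\[
T=\bigoplus_{\varepsilon\in\{0,1\}^n}\CO_Z(\varepsilon).
\]
The bundle $T$ generates $\D^b(Z)$, and $H^{>0}(Z,\CEnd T\otimes\omega_Z^{-t})=0$ for $t\ge0$ by the
K\"unneth formula. So its pullback to the total space of $\omega_Z$, which is a crepant resolution of
$\Spec R$, is a tilting bundle. As in proposition~\ref{vdb}, its module of sections has the form
$R\oplus N$ and gives an NCCR.

The Chern character identifies $K_0(Z)\otimes\QQ$ with $\QQ[h_1,\dots,h_n]/(h_1^2,\dots,h_n^2)$. For
the complement of the vertex in $\Spec R$, the rational Grothendieck group is the quotient of this ring
by the ideal generated by $h=h_1+\dots+h_n$. In this quotient
\[
\ch(T)=\prod_{i=1}^n(2+h_i)=2^ne^{h/2}=2^n .
\]
Hence the class of $\widehat{N}$ in $\Ob(\widehat{R})$ is torsion, where the hat denotes completion at
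the vertex. Applying Theorem~\ref{theo2} with $\CM=\CO_Y$, we conclude that a variety has an NCCR
whenever its completed local rings at all singular points are isomorphic to $\widehat{R}$. In contrast
with the case of nodes, no condition on the class group is needed.

\end{document}
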